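# REDUCEDNESS AND NORMALITY OF THE HILBERT SCHEME OF SPACE CURVES OF LOW GENUS

Claude

*Autonomous unpublished manuscript*

## 1. INTRODUCTION

Let $C\subset\mathbb P^3$ be a smooth irreducible nondegenerate complex curve of degree $d$ and genus $g$, with normal bundle $N_C$. Let $H_{d,g}$ be the open subscheme of the Hilbert scheme parametrizing such curves. Near $[C]$ it is defined by $h^1(N_C)$ equations in a smooth germ of dimension $h^0(N_C)=4d+h^1(N_C)$ (see [S]). We call a component *nonreduced* if it is nonreduced at its generic point.

Mumford [M] found a nonreduced component of $H_{14,24}$, and Gruson and Peskine [GP2] found one of $H_{13,18}$. Many others have followed ([K], [El], [KO]). These examples are obtained by placing the curves on a prescribed surface. Much less is known about an arbitrary component. After work of Ein [Ei] and others, $H_{d,g}$ is known to be irreducible for $g\le d$ (see [KKL]). Guffroy proved that it is smooth for $d\le 11$ [G2], and irreducible if moreover $g\le 2d-9$ [G3]. He also showed that $H_{12,15}$ is singular along a hypersurface [G1].

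In this article we determine, in every degree, a sharp range in which these pathologies are absent. We prove the following (Theorem (4.7)).

> *The scheme $H_{d,g}$ is a reduced local complete intersection for $g\le 2d-9$, and it is normal for $g\le 2d-10$. Both bounds are sharp for infinitely many $d$.*

We also describe the first nonreduced components beyond this range (Theorems (4.4) and (4.6)).

> *If $g\le 2d-1$, the general curve of a nonreduced component lies on a smooth cubic, a Steiner surface or a rational scroll. If moreover $d\ge47$, there is exactly one nonreduced component when $g\ge 2d-8$ and $3d-g\equiv 3 \pmod 6$, and there is none otherwise.*

In particular we identify the smallest example (Corollary (4.8)).

> *The Gruson–Peskine component is the only nonreduced component with $d\le13$ or $g\le20$.*

The main point is to produce a surface from the hypothesis $H^1(N_C)\ne0$ alone. The dual space $H^0(N_C^*\otimes\omega_C)$ is the kernel of the Gaussian map on the relations between linear forms and sections of $\omega_C(-1)$. In section 2 we show that a nonzero element of it, varying in a sufficiently large family, defines a foliation of the family, and that the curves in a leaf sweep out an algebraic surface. In section 3 we classify these surfaces by adjunction and the Hodge index theorem. Section 4 contains the applications. We do not address the irreducibility of $H_{d,g}$.

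## 2. FAMILIES OF CURVES WITH SPECIAL NORMAL BUNDLE

In this section $B\subset H_{d,g}$ is an irreducible locally closed subvariety, with its reduced structure, such that $H^1(N_C)\neq0$ for every $[C]\in B$. We set $\beta=\dim B$.

**Theorem (2.1).** *Suppose $\beta\ge 2g+2$. Then a general curve $C$ of $B$ lies on an irreducible surface $S$ such that the family of curves of $B$ contained in $S$ has dimension at least $\beta-g$ at $[C]$.*

*Proof.* Let $\pi:\mathcal C\to B$ be the universal curve, with fibres $C_t$. Shrinking $B$, we may assume that it is smooth and that $h^0(N_{C_t}^*\otimes\omega_{C_t})$ is constant. We may also assume that there is a section $\sigma$ of $N^*_{\mathcal C/B\times\mathbb P^3}\otimes\omega_{\mathcal C/B}$ which vanishes identically on no fibre. Since $T_tB\subset H^0(N_{C_t})$, contraction with $\sigma$ gives a map
$$\theta:T_B\to\pi_*\omega_{\mathcal C/B}.$$
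After shrinking again, $\theta$ has constant rank. Its kernel $D$ is a subbundle of rank $\rho\ge\beta-g\ge g+2$.

Fix $t_0\in B$, write $C=C_{t_0}$ and $D_0=D_{t_0}$, and let $x$ be a general point of $C$. In general affine coordinates $(z,y_1,y_2)$, the curves $C_t$ are given near $x$ by
$$y_1=\varphi(z,t),\qquad y_2=\psi(z,t),$$
and $\sigma=u\,(dy_2-P\,dy_1-Q\,dz)\otimes dz$. Here $u,P,Q$ are holomorphic functions of $(z,t)$ and $u$ is a unit. Tangent vectors to $B$ act on such functions with $z$ held fixed, and
$$\theta(v)=u\,(v\psi-P\,v\varphi)\,dz. \tag{2.2}$$
The map $v\mapsto v\varphi$ is injective on $D_0$. Indeed, if $v\varphi=0$ then $v\psi=0$, so the section $v$ of $N_C$ vanishes near $x$.

*Step 1: $D$ is involutive.* Let $v,w$ be local sections of $D$. Differentiating the identities $v\psi=P\,v\varphi$ and $w\psi=P\,w\varphi$ gives
$$\theta([v,w])=u\,(vP\cdot w\varphi-wP\cdot v\varphi)\,dz. \tag{2.3}$$
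Thus $\lambda(v,w)=\theta([v,w])$ defines an alternating map $D_0\times D_0\to H^0(\omega_C)$.

Suppose that $\lambda(v,w)\ne0$ for some $v,w\in D_0$, and put
$$U=\{s\in D_0:\lambda(v,s)=0\},\qquad W=\lambda(v,D_0).$$
Both spaces are nonzero, and $\dim U+\dim W=\rho$. If $s\in U$, then (2.3) shows that
$$(sP,s\varphi)=f_s\cdot(vP,v\varphi),\qquad\text{where } f_s=\lambda(s,w)/\lambda(v,w)\in\mathbb C(C).$$
The linear map $s\mapsto f_s$ is injective. For every $s'\in D_0$ we have $f_s\,\lambda(v,s')=\lambda(s,s')\in H^0(\omega_C)$. Multiplication therefore gives a bilinear map $U\times W\to H^0(\omega_C)$ without zero divisors. By Hopf's lemma, as in the proof of Clifford's theorem ([ACGH, Chapter III]), we get $\dim U+\dim W-1\le g$. This contradicts $\rho\ge g+2$.

*Step 2: a leaf sweeps out an algebraic surface.* By Frobenius' theorem there is a germ $\Lambda$ of integral manifold of $D$ through $t_0$, of dimension $\rho$. As $x$ is general, $z$ and $\varphi$ are part of a coordinate system on $\pi^{-1}(\Lambda)$ at $(x,t_0)$. By (2.2), $\psi=G(z,\varphi)$ there, for some holomorphic function $G$. So the curves of $\Lambda$ lie, near $x$, on the smooth analytic surface germ
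$$\Sigma:\ y_2=G(z,y_1).$$

We show that $\Sigma$ is algebraic by a counting argument in the manner of Siegel. Let $V_\nu$ be the space of restrictions to $\Sigma$ of forms of degree $\nu$. Filter it by the order of vanishing along $C$. An element of order at least $j$ has the form
$$F=F_j(z)\,(y_1-\varphi(z,t_0))^j+\text{higher terms}.$$
Take $0\ne v\in D_0$ and an arc in $\Lambda$ with parameter $\tau$ and tangent vector $v$. On the family of curves over this arc, $F$ is divisible by $\tau^j$ near $x$, hence along all of $C$. Therefore $F_j\,(v\varphi)^j$ extends to a section of $\mathcal O_C(\nu)$. Each graded piece of $V_\nu$ thus has dimension at most $h^0(\mathcal O_C(\nu))\le \nu d+1$.

Now take linearly independent $v,v'\in D_0$. Then $v\varphi/v'\varphi$ is a nonconstant rational function on $C$. If $F_j\ne0$, its $j$-th power is a ratio of two sections of $\mathcal O_C(\nu)$, so $j\le \nu d$. Hence $\dim V_\nu\le(\nu d+1)^2$, which is less than $\binom{\nu+3}{3}$ for large $\nu$.

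It follows that $\Sigma$ lies on an irreducible algebraic surface $S$. The curves of $\Lambda$ are irreducible, so they are all contained in $S$. ∎

**Corollary (2.4).** *Suppose $\beta\ge2g+2$. There is an irreducible family $\mathcal S$ of irreducible surfaces in $\mathbb P^3$, of some dimension $m$, such that a general curve $C$ of $B$ lies on a general member $S$ of $\mathcal S$ and is not contained in $\operatorname{Sing}S$. Let $f:Y\to S$ be the minimal resolution of the normalization, and identify $C$ with its strict transform. Then*
$$C^2\ge\beta-1,\qquad \beta\le m+C^2+1-g. \tag{2.5}$$
*Moreover $-K_Y\cdot C\ge3$, and $Y$ is birationally ruled.*

*Proof.* For each $n$, consider the variety of pairs $(t,S)$, where $t\in B$ and $S$ is an irreducible surface of degree $n$ containing $C_t$. Let $J_n$ be the closed subset where the fibre of the projection $(t,S)\mapsto S$ has local dimension at least $\beta-g$. By Theorem (2.1) and countability, an irreducible component $J$ of some $J_n$ dominates $B$. Let $\mathcal S$ be its image in the space of surfaces.

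Since $J_n$ is a union of components of fibres, the general fibre of $J\to\mathcal S$ has dimension $\rho'\ge\beta-g\ge g+2$. Also $\beta\le m+\rho'$. A general curve in such a fibre is not contained in $\operatorname{Sing}S$, and its strict transform moves on $Y$ in a family of dimension $\rho'$. Hence $h^0(\mathcal O_C(C))\ge\rho'>g$. So $\mathcal O_C(C)$ is nonspecial and $\rho'\le C^2+1-g$. This gives (2.5).

Finally $-K_Y\cdot C=C^2-2g+2\ge3$ and $C$ is nef, so all plurigenera of $Y$ vanish. ∎

## 3. CLASSIFICATION OF THE SURFACES

We keep the notation of Corollary (2.4). Let $H$ be the pull-back of a plane to $Y$, and set
$$n=H^2=\deg S\ge2,\qquad K=K_Y,\qquad q=h^1(\mathcal O_Y).$$
We call $S$ a *scroll* if $Y$ is a $\mathbb P^1$-bundle whose fibre $F$ satisfies $H\cdot F=1$. We first bound the number of parameters of $S$.

**Lemma (3.1).** *(i) We have $m\le 9-9q-2K^2+4h^0(H)$.*

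*(ii) If $S$ is a scroll, then $m\le4n+q+1$.*

*Proof.* After a generically finite base change, the maps $f:Y\to\mathbb P^3$ form a smooth family. A tangent vector to $\mathcal S$ at a general point is a form of degree $n$, modulo the equation of $S$. If the corresponding infinitesimal displacement of a general point of $S$ is tangent to $S$, this form vanishes on $S$, and the tangent vector is zero.

(i) The remark just made gives $m\le h^0(N_f)$, where $N_f=f^*T_{\mathbb P^3}/T_Y$. The Euler sequence gives $h^0(f^*T_{\mathbb P^3})\le4h^0(H)-1+q$. Since $Y$ is covered by free rational curves, $h^2(T_Y)=h^0(\Omega^1_Y(K))=0$. Therefore
$$h^1(T_Y)-h^0(T_Y)=-\chi(T_Y)=10(1-q)-2K^2,$$
and (i) follows.

(ii) The rulings define a map of degree $n$ from a smooth curve $\Delta$ of genus $q$ to the Grassmannian of lines. Let $N'$ be its normal sheaf modulo torsion. By the same remark, $m\le h^0(N')$. The bundle $N'$ is globally generated of rank $3$, and $\det N'\subset\omega_\Delta(4)$. Two general sections of $N'$ span a trivial subbundle with quotient $\det N'$. Hence $h^0(N')\le2+(4n+q-1)$. ∎

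**Proposition (3.2).** *Let $B$ be as in section 2.*

*(I) Suppose $g\le2d-1$ and $\beta\ge4d$. Then $d\ge4n$ and $\beta\le2d+g+8$, and one of the following holds:*

*(a) $S$ is a quadric.*

*(b) $S$ is a cubic with at most rational double points, $12\le d\le17$ and $g\ge3d-18$.*

*(c) $(Y,H)=(\mathbb P^2,\mathcal O(2))$ and $C\subset Y$ has degree $10$. Thus $(d,g)=(20,36)$, and $\beta=80$.*

*(d) $S$ is a rational scroll of degree $n\ge3$, and $k=C\cdot F$ satisfies*
$$k\ge4,\qquad g=(k-1)\Big(d-1-\frac{kn}2\Big),\qquad (k-4)(n-2)\le g-2d+8 .$$

*(II) If $g\le2d-10$, then $\beta\le4d-2$.*

*Proof.* For (II) we assume $\beta\ge4d-1$ and seek a contradiction. In both situations $\beta\ge2g+2$, so Corollary (2.4) applies. Put
$$A=K+H,\qquad a=A\cdot C,\qquad p=A\cdot H,\qquad \kappa=-K\cdot C=d-a .$$
Since $C^2+1-g=g-1+\kappa$, the inequalities (2.5) give
$$C^2\ge4d-1,\quad \kappa\ge3,\quad m\ge d+a+2\qquad\text{in (I)},\tag{3.3}$$
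$$C^2\ge4d-2,\quad \kappa\ge20,\quad m\ge d+a+10\qquad\text{in (II)}.\tag{3.4}$$
By the Hodge index theorem $d^2\ge nC^2\ge n(4d-2)$, that is, $d(4n-d)\le2n$. As $d\ge3$, this forces $d\ge4n$.

If $A$ is not nef, the cone theorem provides a $K$-negative extremal ray on which $A$ is negative. By minimality of the resolution, no $(-1)$-curve has $H$-degree zero. So, as usual in adjunction theory, either $S$ is a scroll or $(Y,H)=(\mathbb P^2,\mathcal O(2))$.

*Case 1: $S$ is a scroll.* Let $k=C\cdot F$. From $K\equiv-2H+(n+2q-2)F$ we get
$$C^2=k(2d-kn),\qquad \kappa=2d-k(n+2q-2),$$
$$g=(k-1)\Big(d-1-\frac{kn}{2}\Big)+kq .$$
The inequality $C^2\ge4d-2$ gives $k\ge3$. By (2.5) and Lemma (3.1)(ii),
$$\beta\le 2d+g+8-(k-4)(n-2)-(2k-1)q. \tag{3.5}$$
For $k=3$ the right hand side is $4d+4-2n-2q$, so $n=2$ and $q=0$. Hence $(k-4)(n-2)\ge0$ in all cases, and $\beta\le2d+g+8$. This is a contradiction in (II). In (I) we obtain
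$$(k-4)(n-2)+(2k-1)q\le g-2d+8\le7 .$$

Suppose $q>0$. Then $k=4$, $q=1$, and equality holds in (3.5), so $m=4n+2$. Lemma (3.1)(i) now gives $h^0(H)>n$. The direct image of $\mathcal O_Y(H)$ is thus a special globally generated bundle on an elliptic curve, and so it has a trivial quotient. This means that $S$ is a cone. But cones over plane curves of degree $n$ and geometric genus one depend on only $3n+3<4n+2$ parameters. Hence $q=0$, and we are in (a) or (d).

*Case 2: $(Y,H)=(\mathbb P^2,\mathcal O(2))$.* Let $e$ be the degree of $C$ in $Y$. Then $d=2e\ge16$, $a=-e$ and $m\le15$. This contradicts (3.4). In (I), (2.5) gives $8e\le15+e(e+3)/2$, so $e\ge10$, while $g\le2d-1$ gives $e\le10$. We are in (c), and $\beta=80\le 2d+g+8$.

From now on $A$ is nef. The class $C-2H$ has positive square and positive $H$-degree, so
$$a\ge2p. \tag{3.6}$$
Let $\Gamma\subset Y$ be the pull-back of a general plane. It is a smooth curve of genus $p/2+1\ge1$, so $n\ge3$. We have $K^2=A^2-2p+n$ and $h^0(H)\le1+h^0(\mathcal O_\Gamma(H))$. Lemma (3.1)(i) therefore gives
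$$m\le13-9q-2A^2+4p-2n+4h^0(\mathcal O_\Gamma(H)). \tag{3.7}$$

*Case 3: $A$ is nef and $\mathcal O_\Gamma(H)$ is nonspecial.* Here $h^0(\mathcal O_\Gamma(H))=n-p/2\ge3$, so
$$p\le2n-6,\qquad m\le2n+2p+13 .$$
As $d+a\ge4n+2p$, this contradicts (3.4), and in (I) it gives $n\le5$.

Assume $n\in\{4,5\}$. By (2.5) we have $(C^2+\kappa)/2\ge4d-m$, and therefore
$$C^2\ge7d+a-4n-4p-26 .$$
It follows that $(C-3H)^2\ge9n-2p-26\ge5n-14>0$. Since $C-3H$ has positive $H$-degree, $a\ge3p$. Using (3.3) and the Hodge index theorem we find
$$4n\le d\le2n+11-p,\qquad d^2\ge n(7d-4n-p-26).$$
For $n=4$ these say that $16\le d\le19-p$ and $(d-14)^2\ge28-4p$, with $p\in\{0,2\}$. For $n=5$ they say that $p=0$, $d\in\{20,21\}$ and $d^2\ge35d-230$. Both are impossible.

So $n=3$ and $p=0$. Then $S$ is a normal cubic and $A\equiv0$, so the singularities of $S$ are rational double points. Now (2.5) gives $4d\le\beta\le d+g+18$. Together with $d\ge12$ and $g\le2d-1$, this yields (b) and $\beta\le2d+g+8$.

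*Case 4: $A$ is nef and $\mathcal O_\Gamma(H)$ is special.* Then $n\ge4$, and $\Gamma$ is not hyperelliptic because it carries a birational special series. If $q=0$, the system $|A|$ cuts the complete canonical series on $\Gamma$. The rational surface $Y$ does not dominate $\Gamma$, so the image of $|A|$ is a surface and $A^2\ge1$. Thus $9q+2A^2\ge2$ whatever $q$ is. By (3.7) and Clifford's theorem,
$$m\le4p+c,\qquad\text{where } c=13 \text{ if } n=5 \text{ and } c=15\text{ otherwise}.$$
In (II) we have $m\ge2a+\kappa+10\ge4p+30$, a contradiction.

In (I) write $a=(2+\varepsilon)p$, with $\varepsilon\ge0$ by (3.6). Then (3.3) gives
$$(2+\varepsilon)p+3\le d\le(2-\varepsilon)p+c-2. \tag{3.8}$$
Hence $2\varepsilon p\le c-5$, and $\varepsilon<2$ because $d\ge16$. The class $C-(2+\varepsilon)H$ is orthogonal to the nonzero nef class $A$, so its square is not positive. With $C^2\ge4d-1$ and (3.8), this gives
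$$(2+\varepsilon)^2n-1\le2\varepsilon d\le 2c-10+(c+1)\varepsilon. \tag{3.9}$$

For $n\ge6$ we would get $23+24\varepsilon\le20+16\varepsilon$. For $n=5$ we would get $19+20\varepsilon\le16+14\varepsilon$. For $n=4$ we have $p=4$ and $d\le21-4\varepsilon$, so the first inequality in (3.9) implies $12\varepsilon^2-26\varepsilon+15\le0$, which has no real solution. Case 4 does not occur. ∎

## 4. REDUCEDNESS, NORMALITY AND THE FIRST NONREDUCED COMPONENTS

Let $Y$ be a smooth rational surface and $f:Y\to\mathbb P^3$ a morphism which is birational onto its image. Let $C\subset Y$ be a smooth irreducible curve with $K\cdot C<0$, embedded by $f$. Then $\mathcal O_C(C)$ is nonspecial, $\dim|C|=C^2+1-g$, and $H^1(\mathcal O_Y(C))=H^2(\mathcal O_Y)=0$. Consequently:

**(4.1)** *The curve $C$ extends to every small deformation of $(Y,f)$.*

If $f$ is an immersion at the points of $C$, there is an exact sequence
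$$0\to\mathcal O_C(C)\to N_C\to\mathcal O_C(K+4H)\to0 .$$
It gives
$$h^0(N_C)=\dim|C|+h^0(\mathcal O_C(K+4H)),\qquad h^1(N_C)=h^0(\mathcal O_C(C-4H)). \tag{4.2}$$

We recall the well-known case of quadrics.

**Lemma (4.3).** *A curve lying on a quadric is a smooth point of $H_{d,g}$.*

*Proof.* A smooth curve on a quadric cone is arithmetically Cohen–Macaulay, hence unobstructed by [Es]. Let $C$ have type $(r,s)$ on a smooth quadric, with $r\le s$. If $r\le2$, then $\mathcal O_C(2)$ is nonspecial and $H^1(N_C)=0$. If $r\ge3$, then $h^0(\mathcal O_C(2))=9$, so $h^0(N_C)=\dim|C|+9$. This is the dimension of the family of such curves. ∎

**Theorem (4.4).** *Let $g\le2d-1$, and let $\mathcal H$ be a component of $H_{d,g}$ whose general curve $C$ has $H^1(N_C)\ne0$. Then $\dim\mathcal H\le2d+g+8$, and one of the following holds:*

*(a) $C$ lies on a quadric, and $\mathcal H$ is generically smooth.*

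*(b) $C$ lies on a smooth cubic, $12\le d\le17$ and $g\ge3d-18$. If $d\le13$, then $\mathcal H$ is generically smooth.*

*(c) $(d,g)=(20,36)$, $C$ is the image of a plane curve of degree $10$ on a Steiner surface (a general projection of the Veronese surface), and $\mathcal H$ is nonreduced.*

*(d) $C$ is a $k$-section of a rational scroll of degree $n$, with $k$ and $n$ as in (3.2)(d), and $\mathcal H$ is nonreduced. The numbers $n,k,d$ determine $\mathcal H$, and $k=4$ if $d\ge47$.*

*Proof.* Apply Proposition (3.2)(I) to $B=\mathcal H_{\rm red}$. Case (a) is settled by Lemma (4.3).

In the other cases the pair $(Y,f)$ deforms, respectively, to:

- a smooth cubic, by moving the six blown-up points into general position;
- a general projection of the Veronese surface;
- a general projection of the balanced rational normal scroll of degree $n$.

For the last of these, recall that a globally generated bundle on $\mathbb P^1$ deforms to the balanced one together with all its sections. By (4.1), $C$ follows these deformations. For a fixed divisor class, the curves so obtained form an irreducible family, and $\mathcal H$ is its closure. In particular $n,k,d$ determine $\mathcal H$ in case (d).

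We may thus suppose $(Y,f,C)$ general. Then $f$ is an immersion outside a finite set. The system $|C|$ has no base points, since $q=0$ and $C^2\ge2g+1$. So (4.2) applies.

(b) Here $h^1(N_C)=h^1(\mathcal O_C(3))=h^0(\mathcal O_Y(C-4H))$. If $d\le13$, it follows that $C$ is linearly equivalent to $4H$, or to $4H$ plus a line. Then $(d,g)$ is $(12,19)$ or $(13,22)$, and $h^1(N_C)=1$. In both cases $h^0(N_C)=4d+1=\dim|C|+19=\dim\mathcal H$.

(c) We have $h^0(N_C)=65+21>80=\dim\mathcal H$.

(d) The divisor $K+4H=2H+(n-2)F$ has $6n-3$ independent sections. No nonzero section vanishes on $C$, because $k>2$. Therefore
$$h^0(N_C)\ge\dim|C|+6n-3>\dim|C|+4n+1\ge\dim\mathcal H,$$
and $\mathcal H$ is nonreduced.

Finally let $k\ge5$. Since $(k-4)(n-2)\le7$, we have $k=5$ and $n\le9$, or $k=6$ and $n\le5$, or $k=7$ and $n\le4$, or $8\le k\le11$ and $n=3$. The condition $g\le2d-1$ reads
$$(k-3)d\le(k-1)\Big(1+\frac{kn}{2}\Big)-1,$$
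which gives $d\le46$ in each case. ∎

We turn to existence. Families of curves on rational scrolls were studied in [MS]. For $n=3$, the construction below gives the Gruson–Peskine component, and a singular hypersurface of $H_{12,15}$ as in [G1].

**Proposition (4.5).** *Let $n\ge3$ and $b\ge0$. Let $f:Y\to\mathbb P^3$ be a general projection of the balanced rational normal scroll of degree $n$, and let $C\in|4H+bF|$ be general. Then $f$ embeds $C$, with*
$$d=4n+b,\qquad g=6n+3b-3 .$$
*These curves form an irreducible family $W_{n,b}\subset H_{d,g}$ of dimension $2d+g+8$. Moreover $H^1(N_C)\ne0$ and $h^0(N_C)>\dim W_{n,b}$.*

*Proof.* The subschemes of length two of $Y$ contracted by $f$ form a family of dimension at most one. Each imposes two conditions on the very ample system $|C|$. So $f$ embeds $C$.

The surfaces $f(Y)$ depend on $4(n+2)-1-\dim\operatorname{Aut}Y=4n+1$ parameters, and $\dim|C|=10n+5b+4$. The sum is $2d+g+8$, so we must check that the curve determines the surface.

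The system $|C|$ cuts the complete series of degree $4$ on each ruling. Hence the covering $C\to\mathbb P^1$ is simply branched, and it does not factor. As $g>9$, the Castelnuovo–Severi inequality shows that $C$ has no other base point free pencil of degree $4$. The surface is the union of the lines spanned by the divisors of this pencil.

By (4.2), $h^1(N_C)=h^0(\mathcal O_C(bF))>0$ and $h^0(N_C)\ge\dim|C|+6n-3>\dim W_{n,b}$. ∎

Note that $g-2d=b-2n-3$ and $3d-g=6n+3$ for these curves.

**Theorem (4.6).** *(i) If $n\ge3$ and $2n-5\le b\le2n+2$, the closure of $W_{n,b}$ is a nonreduced component of $H_{d,g}$.*

*(ii) The curves in (4.4)(c) form a nonreduced component of $H_{20,36}$.*

*(iii) Let $d\ge47$ and $g\le2d-1$. Then $H_{d,g}$ has exactly one nonreduced component if $g\ge2d-8$ and $3d-g\equiv3\pmod6$, and it has none otherwise.*

*Proof.* (i) The hypothesis on $b$ says that $2d-8\le g\le2d-1$. A component strictly containing $\overline{W}_{n,b}$ would have dimension greater than $2d+g+8\ge4d$. Its general curve would then have $H^1(N_C)\neq0$, contradicting Theorem (4.4). So $\overline W_{n,b}$ is a component, and it is nonreduced by Proposition (4.5).

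(ii) As in Proposition (4.5), a general plane curve of degree $10$ is embedded by $f$. Since $20>16$, its image lies on a single quartic and on no surface of lower degree. The family thus has dimension $15+65=80=4d$, while $h^0(N_C)=86$.

A strictly larger component would be of type (4.4)(d), with $n\ge4$ and $(k-4)(n-2)\le4$. Its curves would have gonality at most $6$. But a smooth plane curve of degree $10$ has gonality $9$.

(iii) By Theorem (4.4), a nonreduced component is of type (d) with $k=4$. This forces $g\ge2d-8$ and $3d-g=6n+3$, and the component is then unique. Conversely, if these conditions hold, then $n\ge3$ and (i) applies with $b=d-4n$. ∎

We have not determined which of the finitely many families with $k\ge5$ in (4.4)(d) are components. This is not needed for our main result.

**Theorem (4.7).** *Suppose that $H_{d,g}$ is nonempty.*

*(i) If $g\le2d-9$, the general curve of every component of $H_{d,g}$ has $H^1(N_C)=0$, and $H_{d,g}$ is a reduced local complete intersection of dimension $4d$.*

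*(ii) If $g\le2d-10$, then $H_{d,g}$ is normal.*

*(iii) Both bounds are sharp. For every $n\ge3$, the scheme $H_{d,2d-8}$ has a nonreduced component when $d=6n-5$, and $H_{d,2d-9}$ is not normal when $d=6n-6$.*

*Proof.* (i) Every component has dimension at least $4d>2d+g+8$. By Theorem (4.4), its general curve has $H^1(N_C)=0$, so it is generically smooth of dimension $4d$. The local description recalled in the introduction now shows that $H_{d,g}$ is a local complete intersection. It is therefore Cohen–Macaulay and generically reduced, hence reduced.

(ii) The singular locus is contained in the locus where $H^1(N_C)\ne0$. By Proposition (3.2)(II), the latter has codimension at least two. Serre's criterion gives normality.

(iii) The first assertion is Theorem (4.6)(i) with $b=2n-5$. For the second, take $b=2n-6$ in Proposition (4.5). Then $g=2d-9$ and $\dim W_{n,b}=4d-1$. By (i), $H_{d,g}$ has pure dimension $4d$, whereas $h^0(N_C)>4d$ along $W_{n,b}$. So $H_{d,g}$ is singular in codimension one. ∎

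**Corollary (4.8).** *The Gruson–Peskine component $\overline W_{3,1}\subset H_{13,18}$ is the only nonreduced component of any $H_{d,g}$ with $d\le13$ or $g\le20$.*

*Proof.* Suppose first that $g\ge2d$. Then $d\le13$, and $d>6$ by Castelnuovo's bound. By Halphen's bound [GP1], a curve of such degree lying on no quadric has genus at most $1+d(d-3)/6<2d$. So all curves of $H_{d,g}$ lie on quadrics, and Lemma (4.3) applies.

Let now $g\le2d-1$. A nonreduced component is of type (b), (c) or (d) in Theorem (4.4). In type (b) we have $d\ge14$ and $g\ge24$. In type (c) we have $(d,g)=(20,36)$.

In type (d) with $k\ge5$ we have $g\ge2d-7$ and $d\ge4n$. If $d\le13$, then $n=3$. The genus formula then gives $g\le14$ for $d=12$ and $g\le18$ for $d=13$, contradicting $g\ge2d-7$. So $d\ge14$ and $g\ge21$.

In type (d) with $k=4$ the component is $\overline W_{n,b}$ with $n\ge3$ and $b\ge2n-5$. Then $d\ge14$ and $g\ge21$, unless $(n,b)=(3,1)$. ∎
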